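\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\D}{\mathcal D}\newcommand{\M}{\mathcal M}
\newcommand{\rot}{\operatorname{rot}}\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Mod}{\operatorname{Mod}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\begin{document}
\title{On the non-existence of occult period maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
We determine the spaces of smooth hypersurfaces that carry a non-constant period map to a complex ball. No assumption is made on the dimension of the ball, on the monodromy, or on the way the map is constructed. In positive dimension, they are the spaces of plane cubics, quartics and quintics, of cubic surfaces, and of cubic threefolds. We also treat complete intersection curves on a quadric, and we bound from below the rank of any Shimura variety that receives a non-constant map from a moduli stack of hypersurfaces or of curves.

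\section{Introduction}

Allcock, Carlson, Toledo \cite{ACT1,ACT2}, Looijenga, Swierstra \cite{LS} and Kondo \cite{K1,K2} used auxiliary cyclic covers to attach points of ball quotients to cubic surfaces, to cubic threefolds, and to curves of genus $3$ and $4$. Kudla and Rapoport \cite{KR} interpreted these \emph{occult period maps} as families of abelian varieties of Picard type. Their arithmetic and orbifold aspects were taken up in \cite{Ach,Zh}, and Engel \cite{En} has recently described an example of dimension $12$.

Are there more such maps for hypersurfaces? The last remark of \cite{KR} observes that constructions of the known kind give no further embeddings, and leaves open the case of complete intersections. But an inspection of Hodge numbers says nothing about constructions that have not been thought of. The purpose of this paper is to exclude these as well.

We therefore use the term in a wide sense. Let $U$ be a connected complex manifold or orbifold, and let $\D$ be a bounded symmetric domain. A \emph{period map} on $U$ with values in $\D$ is a holomorphic map
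\[
p:\widetilde U\to\D
\]
on the universal cover which is equivariant for some homomorphism $\rho:\pi_1(U)\to\Aut(\D)$. We do not ask that $p$ be dominant or generically finite, nor that $\rho$ have discrete image. Every morphism of stacks from $U$ to a Shimura variety defines a period map.

Let $U_{n,d}$ be the space of non-singular forms of degree $d$ in $n+2$ variables.

\begin{theo}\label{main}
Let $n\ge1$ and $d\ge3$. There is a non-constant period map on $U_{n,d}$ with values in a complex ball if and only if $(n+2)(d-2)<2d$, that is,
\[
(n,d)\in\{(1,3),\ (1,4),\ (1,5),\ (2,3),\ (3,3)\}.
\]
\end{theo}

In all other cases, every family of polarized abelian varieties of Picard type of signature $(m,1)$ over the moduli stack of smooth hypersurfaces is therefore isotrivial, whatever the value of $m$. For general targets we have the following bound.

\begin{theo}\label{rank}
Let $n\ge4$ and $d\ge3$. If there is a non-constant period map on $U_{n,d}$ with values in $\D$, then $\rk\D\ge\lfloor\sqrt{n+2}\rfloor$.
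\end{theo}

Kondo's example in genus $4$ belongs to two series: the complete intersections of type $(2,d)$ in $\PP^3$, and the curves of genus $g$. It does not continue in either.

\begin{theo}\label{quadric}
Let $d\ge2$. The space of equations of smooth curves of bidegree $(d,d)$ on $\PP^1\times\PP^1$ carries a non-constant period map with values in a complex ball if and only if $d\le3$.
\end{theo}

\begin{theo}\label{mg}
Let $g\ge3$. If there is a non-constant period map on the stack $\M_g$ with values in $\D$, then $\rk\D\ge g-1$.
\end{theo}

The Jacobian gives a period map with $\rk\D=g$. The closest earlier result known to us is Farb's theorem \cite{Fa} that it is the only non-constant holomorphic map from $\M_g$ to $\mathcal A_h$ with $h\le g$; see \cite{Zho,DSS} for related rigidity statements. These results restrict the dimension of the target. Here it is arbitrary.

Let us explain the proof. A period map defines a real-valued function $\tau$ on loops in $U_{n,d}$, a rotation number. It vanishes on small loops around the discriminant, and it is positive on the loop which rotates one variable. It is additive on every subgroup that does not act through a non-compact semisimple group. Now consider forms $f_1+f_2$ in two disjoint sets of variables, and the loop $\sigma$ around the locus where $f_1$ has a node. If $\tau(\sigma)=0$, then $\tau$ fails to be additive on the two commuting groups obtained by varying $f_1$ and $f_2$. If $\tau(\sigma)\ne0$, it fails to be additive on the commuting local groups at two different nodes. In both cases $\D$ has rank at least two.

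Rotation numbers for Hermitian groups are a standard tool, cf.\ \cite{BIW}. So is the use of commuting subgroups to restrict actions of mapping class groups, cf.\ \cite{Br}. The existence statements above are due to the authors already mentioned and to Carlson, Toledo \cite{CT}. Our contribution is the non-existence.

In sections \ref{rot} and \ref{disc} we construct $\tau$, and in section \ref{local} the commuting local groups. Sections \ref{hyp}, \ref{quad}, \ref{plane} and \ref{curves} treat hypersurfaces of dimension at least two, curves on a quadric, plane curves, and curves of genus $g$. The last section lists what remains open.

\section{Rotation numbers}\label{rot}

We take $\D$ in its Harish-Chandra realization, which is convex. Let $K(z,w)$ be the Bergman kernel, and set $k(z)=\log K(z,z)$ and $\omega=dd^ck$. Our convention is that $d^c\Re\psi=d\Im\psi$ for holomorphic $\psi$. The group $G=\Aut(\D)$ is open in the real algebraic group of automorphisms of its Lie algebra.

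Let $\widehat G$ be the group of pairs $(g,\psi)$, where $g\in G$ and $\psi$ is a holomorphic function on $\D$ with $k\circ g-k=\Re\psi$. The product is
\[
(g,\psi)(g',\psi')=(gg',\psi\circ g'+\psi').
\]
Up to an imaginary constant, $\psi=-2\log J_g$, where $J_g$ is the Jacobian determinant. Thus $\widehat G$ is a central extension of $G$ by $\R$.

The function $J_g$ is a constant multiple of $K(\,\cdot\,,g^{-1}0)$. Hence $1/J_g$ is a polynomial of bounded degree without zeros in $\D$. By restricting to segments we see that
\begin{equation}\label{osc}
|\Im\psi(z)-\Im\psi(z')|\le C\qquad\text{for }(g,\psi)\in\widehat G,\quad z,z'\in\D,
\end{equation}
where $C$ depends only on $\D$. It follows that $d\psi(0)$ is bounded. Since $G$ is transitive, \emph{$dk$ is bounded in the Bergman metric}.

By \eqref{osc}, the continuous function $q(g,\psi)=\Im\psi(0)/2\pi$ is additive up to a bounded error. Therefore
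\[
\rot(\hat g)=\lim_{j\to\infty}q(\hat g^{\,j})/j
\]
exists and is invariant under conjugation. Multiplying $\hat g$ by the central element $(1,it)$ adds $t/2\pi$ to it.

We call a subgroup of $G$ \emph{large} if the Lie algebra of its Zariski closure contains a non-compact simple subalgebra.

\begin{lem}\label{large}
(i) If $H\subset G$ is not large, then $\rot$ is additive on the inverse image of $H$ in $\widehat G$.

(ii) If $H_1,\dots,H_r$ are large and commute with each other, then $r\le\rk\D$.
\end{lem}

\begin{proof}
(i) The Zariski closure of $H$ has compact Levi factor and finitely many components. So the inverse image $\widehat H$ of the closure of $H$ is an amenable locally compact group. For $a\in\widehat H$, let $\chi(a)$ be the value of a left invariant mean on the bounded function $b\mapsto q(ab)-q(b)$. Then $\chi$ is a homomorphism and $\chi-q$ is bounded. Hence $\chi=\rot$.

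(ii) The Zariski closures commute. So the Lie algebra of $G$ contains a direct sum of $r$ non-compact simple algebras, and its real rank is at least $r$.
\end{proof}

Once $\rho$ is given, we call a subgroup of $\pi_1(U)$ large if its image is large.

\section{Discriminant complements}\label{disc}

Let $A$ be a finite-dimensional complex vector space, $\Delta\subset A$ an irreducible homogeneous hypersurface, and $U=A\setminus\Delta$. A \emph{meridian} is the boundary of a holomorphic disc which meets $\Delta$ exactly once, transversally at a smooth point. The meridians form one conjugacy class, which generates $\pi=\pi_1(U)$. We identify conjugacy classes with free loops.

\begin{prop}\label{tau}
To a non-constant period map on $U$ one can attach a conjugation invariant function $\tau:\pi\to\R$ with the following properties.

(i) $\tau$ is additive on every subgroup which is not large, in particular on abelian subgroups.

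(ii) $\tau\ge0$ on the boundary of a holomorphic disc which meets $\Delta$ only at its center.

(iii) $\tau$ vanishes on meridians.

(iv) The value $c$ of $\tau$ on the loop $\theta\mapsto e^{i\theta}F$ is positive.
\end{prop}

\begin{proof}
The form $T=p^*\omega$ descends to $U$. By the Schwarz lemma it is dominated by a multiple of the Poincar\'e metric near the smooth points of $\Delta$, so it has locally finite mass there. By the theorems of Skoda--El Mir \cite[III.2]{Dem} and Harvey \cite{Ha}, it extends to a closed positive current on $A$ without mass on $\Delta$. Write $T=dd^c\varphi$, with $\varphi$ plurisubharmonic on $A$ and smooth on $U$.

By Liouville's theorem, $p$ is constant along the lifts of the punctured lines $\C^\times F$. So $T$ is invariant under $\C^\times$ and vanishes on these lines. After averaging $\varphi$ over the unit circle, we have
\[
\varphi(\lambda F)=\varphi(F)+c(F)\log|\lambda|\qquad(F\in U)
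\]
for some real number $c(F)$.

On $\widetilde U$ write $k\circ p-\varphi=\Re\Phi$, with $\Phi$ holomorphic. For $\gamma\in\pi$ there is a unique element $\hat\rho(\gamma)=(\rho(\gamma),\psi_\gamma)$ of $\widehat G$ with
\[
\Phi\circ\gamma-\Phi=\psi_\gamma\circ p,
\]
and $\hat\rho$ is a homomorphism. Set $\tau=-\rot\circ\hat\rho$. Then (i) follows from Lemma \ref{large}.

Integrate $d^c\varphi=d^c(k\circ p)-d\Im\Phi$ over the $j$-fold iterate of a loop $\gamma$, divide by $j$, and let $j\to\infty$. By \eqref{osc} and the boundedness of $dk$, we obtain
\begin{equation}\label{est}
\Big|\,\tau(\gamma)-\frac1{2\pi}\int_\gamma d^c\varphi\,\Big|\le C'\cdot\operatorname{length}(p\circ\gamma).
\end{equation}
Consider a disc as in (ii), with coordinate $t$. For the circle $|t|=r$, the right side of \eqref{est} tends to zero with $r$, by the Schwarz lemma. Hence the value of $\tau$ on the boundary is the Lelong number at $t=0$ of the restriction of $\varphi$ to the disc. This proves (ii).

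If the value on meridians were $\nu>0$, we would have $\varphi\le\nu\log|t|+O(1)$ near a smooth point of $\Delta$, where $t$ is a local equation of $\Delta$. Then $T$ would have mass on $\Delta$. This proves (iii).

Finally, \eqref{est} gives $c(F)=c$, and $c\ge0$ by (ii). If $c=0$, then $\varphi$ descends to a plurisubharmonic function on $\PP(A)$ and is constant. Then $T=0$, and $p$ is constant.
\end{proof}

We will use (i) and (iii) in the following form:
\begin{equation}\label{crit}
\text{\emph{a subgroup generated by meridians is large unless $\tau$ vanishes on it.}}
\end{equation}

Suppose that $A$ is the space of forms of degree $d$ in $N$ variables and $\Delta$ is the discriminant. The $N$ loops given by $x_j\mapsto e^{i\theta}x_j$ commute. They are freely homotopic, because $\mathrm{GL}_N(\C)$ and $U$ are connected. Their product is the loop $e^{id\theta}F$. Therefore
\begin{equation}\label{var}
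\tau(\text{rotation of one variable})=cd/N>0.
\end{equation}

Below we often parametrize families of forms by a Zariski open subset of an affine space. It is then understood that the parameters are restricted to a compact subset which carries the fundamental group and the loops under consideration. Small constants are chosen afterwards.

\section{Commuting local monodromy}\label{local}

Let $A$ be the space of forms of degree $d\ge3$ in $x_1,\dots,x_N$, and fix a non-constant period map on $U$. Let $e_1,\dots,e_N$ be the coordinate points of $\PP^{N-1}$.

Let $F_0\in A$ have exactly the singular points $e_1,\dots,e_r$. Suppose we are given weights $0<w_j\le1/2$ for the variables, with
\[
w_1=\dots=w_r>1/d,
\]
such that for $i\le r$
\[
F_0|_{x_i=1}=Q_i+(\text{terms of weight}>1),
\]
where $Q_i$ has weight $1$ and an isolated critical point. The Milnor number $\mu_i$ of $F_0$ at $e_i$ is then that of $Q_i$, cf.\ \cite[\S12]{AGV}.

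The form $F_0+\sum_{i\le r}t_ix_i^d$ is non-singular for all small non-zero $t_i$. Indeed, in the chart $x_i=1$ its only critical point near $e_i$ is $e_i$ itself, since the Milnor number there has not changed, and its value there is $t_i$. Let $\gamma_i$ be the loop in which $t_i$ turns once around $0$.

\begin{lem}\label{loc}
There are subgroups $H_1,\dots,H_r$ of $\pi$ which commute with each other, such that $H_i$ is generated by meridians and contains a conjugate of $\gamma_i$. If $\tau(\gamma_i)\ne0$ for all $i$, then $\rk\D\ge r$.
\end{lem}

\begin{proof}
Choose general linear forms $\ell_i=\sum_{j\ne i}a_{ij}x_j$. Then $Q_i+\ell_i$ has $\mu_i$ non-degenerate critical points with distinct values. Let $K_i\subset\C$ be a large closed disc with small open discs around the negatives of these values removed. For $\eta>0$ set
\[
F_{\eta,s}=F_0+\sum_{i\le r}x_i^{d-1}\Big(\eta s_ix_i+\sum_{j\ne i}\eta^{1-w_j}a_{ij}x_j\Big).
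\]
In the chart $x_i=1$ substitute $x_j=\eta^{w_j}\xi_j$. The summands with index different from $i$ are then $O(\eta^{1+(d-2)w_1})$. Hence
\[
\eta^{-1}F_{\eta,s}\longrightarrow Q_i(\xi)+\ell_i(\xi)+s_i\qquad(\eta\to0),
\]
uniformly on compact sets. This accounts for all $\mu_i$ critical points of $F_{\eta,s}$ near $e_i$. For small $\eta$ there are no singular points away from $e_1,\dots,e_r$. So $s\mapsto F_{\eta,s}$ maps $K_1\times\dots\times K_r$ to $U$.

Let $H_i$ be the image of $\pi_1(K_i)$. In each removed disc exactly one critical value vanishes, and it has a simple zero. So the inner boundary circles of $K_i$ are meridians. To see that the outer circle is homotopic to $\gamma_i$, put the other parameters on their outer circles and let the $a_{ij}$ tend to zero. The last assertion follows from \eqref{crit} and Lemma \ref{large}(ii).
\end{proof}

\section{Hypersurfaces of dimension at least two}\label{hyp}

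Set $N=n+2$.

\begin{prop}\label{ts}
Let $m\ge2$ and $d\ge3$, with $(m,d)\ne(2,3)$. If there is a non-constant period map on $U_{n,d}$ with values in $\D$, then
\[
\rk\D\ge\min\big(m,\lfloor N/m\rfloor\big).
\]
\end{prop}

\begin{proof}
We may assume that $l=\lfloor N/m\rfloor\ge2$. A sum of non-singular forms in disjoint sets of variables is non-singular. Let $\sigma$ be the loop
\[
f(x_1,\dots,x_m)+h(x_{m+1},\dots,x_N),
\]
where $h$ is fixed and non-singular, and $f$ runs through a meridian of $U_{m-2,d}$. Its free homotopy class depends neither on $h$ nor on which $m$ variables are used.

Suppose that $\tau(\sigma)=0$. Choose $l$ disjoint blocks of $m$ variables, and a fixed non-singular form in the remaining variables. Addition of forms gives a map $(U_{m-2,d})^l\to U_{n,d}$, and hence $l$ subgroups of $\pi$ which commute with each other. Each is generated by conjugates of $\sigma$, and each contains the rotation of a variable. By \eqref{var}, $\tau$ is additive on none of them. So they are all large, and $\rk\D\ge l$.

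Suppose that $\tau(\sigma)\ne0$. Let $f_0$ be a general form in $m$ variables which is singular at the $m$ coordinate points. These points are nodes, and there are no other singular points. For $d\ge4$ this follows from Bertini's theorem. For $d=3$ and $m\ge3$ the coordinate lines are in the base locus, and one uses the monomials $x_ix_jx_k$ to check it along these lines.

Apply Lemma \ref{loc} to $F_0=f_0+h$, with $r=m$, giving weight $1/2$ to $x_1,\dots,x_m$ and weight $1/d$ to the other variables. Each $\gamma_i$ is homotopic to $\sigma$. Hence $\rk\D\ge m$.
\end{proof}

Taking $m=2$ for $d\ge4$ and $m=3$ for $d=3$, we obtain the non-existence part of Theorem \ref{main} for $n\ge2$. The same choice gives Theorem \ref{rank} for $4\le n\le6$. For $n\ge7$ we take $m=\lfloor\sqrt N\rfloor$.

Let us recall the proof of the existence part of Theorem \ref{main}, cf.\ \cite{CT}. Let $R$ be the Jacobian ring of a non-singular form $F$; its socle has degree $N(d-2)$. If $d\nmid N$, one eigenspace of $\mu_d$ on the primitive middle cohomology of the cyclic cover $y^d=F$ has Hodge components
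\[
R^0,\ R^d,\ R^{2d},\ \dots
\]
If $d\mid N$, the same holds for the primitive cohomology of the hypersurface itself. In the five cases of the theorem, $R^{2d}=0$ and $R^d\ne0$. So the line $R^0$ defines a point of a ball of dimension $\dim R^d$. The differential of the resulting period map is the surjection $A\to R^d$.

\section{Curves on a quadric}\label{quad}

We now prove Theorem \ref{quadric}. For $d=2$ the curves have genus one, and for $d=3$ we have Kondo's map \cite{K2}. So let $d\ge4$, and suppose we are given a non-constant period map with $\rk\D=1$. We use affine coordinates $x,y$. The argument for \eqref{var} shows that $\tau$ has the value $cd/2$ on the rotation of $x$.

The fundamental group of the space of monic square-free polynomials $f(x)$ of degree $a$ is the braid group $B_a$. It is generated by the conjugates of a loop $\sigma_a$ around the discriminant. We denote by $\Omega_a$ the full twist $\theta\mapsto e^{ia\theta}f(e^{-i\theta}x)$.

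For $f(x)$ and $g(y)$ monic and square-free of degree $d$, the curve $fg=0$ has $d^2$ nodes and no other singularities. The curves $fg+\varepsilon=0$, with $\varepsilon\ne0$ small, are smooth. They define a homomorphism
\[
B_d\times B_d\times\Z\to\pi.
\]

\begin{lem}\label{nodes}
The function $\tau$ vanishes on the loop in which $\varepsilon$ turns around $0$.
\end{lem}

\begin{proof}
Replace $\varepsilon$ by $\varepsilon E(x,y)$, where $\deg_xE<\deg f$ and $\deg_yE<\deg g$. The values of $E$ at the nodes $(x_i,y_j)$ are free parameters. The critical value near $(x_i,y_j)$ is $\varepsilon E(x_i,y_j)+O(\varepsilon^2)$. Let each value run through the unit circle. We obtain a torus in $U$ whose coordinate circles are meridians, and our loop is their product.
\end{proof}

\begin{lem}\label{two}
We have $\tau(\sigma_d)=0$, for either factor $B_d$.
\end{lem}

\begin{proof}
Fix $g$. Replace $\varepsilon$ by $P(y)=\varepsilon P_1(y)$, where $P_1$ is a general polynomial of degree $d$ close to $1$. The curve becomes
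\[
f(x)=-P(y)/g(y).
\]
The right side has simple critical points with distinct values. Let $\Sigma$ be the set of these values; it shrinks to $0$ with $\varepsilon$. The curve is singular exactly when a critical value of $f$ lies in $\Sigma$.

Since $\deg f\ge4$, there is a polynomial with two double roots and all other roots simple. Deform it in a two-parameter family, using the two small critical values $u_1,u_2$ as coordinates, with $|u_i|\le r$. Take $\varepsilon$ small, and let $K$ be the disc $|u|\le r$ with small discs around the points of $\Sigma$ removed. We obtain a map $K\times K\to U$.

The two factors give commuting subgroups which are generated by meridians. Each contains the outer circle, which represents $\sigma_d$. If $\tau(\sigma_d)\ne0$, both are large by \eqref{crit}, and this contradicts $\rk\D=1$.
\end{proof}

The rotation of $x$ is the product of three commuting loops, because
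\[
f(e^{i\theta}x)g+\varepsilon=e^{id\theta}\big(e^{-id\theta}f(e^{i\theta}x)\,g+e^{-id\theta}\varepsilon\big).
\]
Lemma \ref{nodes} now gives $cd/2=cd-\tau(\Omega_d)$, so that $\tau(\Omega_d)\ne0$. By Lemma \ref{two}, $\tau$ is additive on neither factor $B_d$. So both factors are large, and this contradiction proves Theorem \ref{quadric}.

\section{Plane curves}\label{plane}

To finish the proof of Theorem \ref{main}, let $d\ge6$, and suppose we are given a non-constant period map on $U_{1,d}$ with $\rk\D=1$. The variables are $x,y,z$, and $o=(1:0:0)$.

For $2\le m\le d-2$, the forms $F$ whose only singularity is an ordinary $m$-fold point at $o$ form a connected family. Let $\nu_m$ be the value of $\tau$ on the loop $F+\delta x^d$, where $\delta$ runs through a small circle around $0$.

\begin{lem}\label{mult}
If $2m\le d+1$, then $\nu_m=0$.
\end{lem}

\begin{proof}
A general curve with $m$-fold points at $(1:0:0)$ and $(0:1:0)$ has ordinary singularities there and no others. (If $2m=d+1$, it contains the line $z=0$, which meets the residual curve only at these two points.) Apply Lemma \ref{loc} with $r=2$ and all weights equal to $1/m$. Both $\tau(\gamma_i)$ are equal to $\nu_m$.
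\end{proof}

Next we consider double lines. Let $R$ be a form of degree $d-2$ and $P(y,z)$ a form of degree $d$. We call the pair \emph{admissible} if $P\cdot R(0,y,z)$ is square-free. Then, for small $t\ne0$, the curve
\begin{equation}\label{dl}
x^2R+tP=0
\end{equation}
is smooth near the line $x=0$, locally uniformly in the pair. Indeed, near a zero of $R$ on the line, the function $x^2R/P$ has no critical value other than $0$. Elsewhere near the line, the derivative with respect to $x$ forces a singular point to have $x=0$, and then $P$ has a multiple root.

The admissible pairs with $R$ non-singular form a connected family. Let $\mu$ be the value of $\tau$ on the loop \eqref{dl} for such a pair, where $t$ runs through a small circle around $0$.

\begin{lem}\label{double}
We have $\mu=0$.
\end{lem}

\begin{proof}
By Proposition \ref{tau}(ii), $\mu\ge0$. Let $(Q(y,z),P)$ be admissible, and consider
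\[
x^2Q+tP+\delta x^d.
\]
Whether this form is singular depends only on $t^{d-2}\delta^2$. So it is non-singular for all small non-zero $t,\delta$. The value of $\tau$ is $\mu$ on the $t$-loop and $\nu_{d-2}$ on the $\delta$-loop. Rotating $x$ and using \eqref{var}, we obtain
\[
cd/3=2c-2\mu+(d-2)\nu_{d-2}.
\]
Suppose that $\mu>0$. Since $d\ge6$, it follows that $\nu_{d-2}>0$.

Fix $Q$, and let $V$ be the affine space of forms $x^2Q+xP_1(y,z)+P(y,z)$. They all have an ordinary $(d-2)$-fold point at $o$ with tangent cone $Q$. Those with a further singular point form an irreducible hypersurface $\Delta'\subset V$, the image of an affine bundle over $\PP^2\setminus\{o\}$. Its general member has just one further singular point, a node. This is because the branch form $P_1^2-4QP$ of the projection from $o$ can be any binary form of degree $2d-2$.

Apply the perturbation in the proof of Lemma \ref{loc}, with $r=1$, to all forms in a large compact subset $K'$ of $V\setminus\Delta'$. The limit $Q+\ell+s$ is the same for all of them. We therefore obtain a map $K\times K'\to U_{1,d}$, and hence two commuting subgroups generated by meridians. On the first, $\tau$ takes the value $\nu_{d-2}$. On the second it takes the value $\mu$, on the loop $x^2Q+e^{i\theta}P$. By \eqref{crit} both are large, a contradiction.
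\end{proof}

Now write $d=a+b$ with $|a-b|\le1$, so that $a,b\ge3$. Let $f(x,z)$ and $g(y,z)$ be square-free of degrees $a$ and $b$, monic in $x$ and $y$ respectively. The curve $fg=0$ has $ab$ nodes, an ordinary $b$-fold point at $o$, and an ordinary $a$-fold point at $(0:1:0)$. So the forms
\begin{equation}\label{pencils}
fg+\varepsilon z^d+\delta x^d+\delta'y^d,\qquad 0<|\delta|,|\delta'|\ll|\varepsilon|\ll1,
\end{equation}
are non-singular. They define a homomorphism $B_a\times B_b\times\Z^3\to\pi$.

The function $\tau$ vanishes on $\Z^3$. For the $\varepsilon$-loop, the proof of Lemma \ref{nodes} applies, since the terms $E$ used there do not change the tangent cones at the two multiple points. For the other two loops the values are $\nu_b$ and $\nu_a$, which vanish by Lemma \ref{mult}. Rotating $x$, resp.\ $y$, as in section \ref{quad}, we find
\begin{equation}\label{twist}
\tau(\Omega_a)=c\,(a-d/3)>0,\qquad\tau(\Omega_b)=c\,(b-d/3)>0.
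\end{equation}

\begin{lem}\label{sigma}
We have $\tau(\sigma_a)=\tau(\sigma_b)=0$.
\end{lem}

\begin{proof}
By symmetry it suffices to treat $\sigma_a$. Fix $g$ and put $P_0=\varepsilon z^d+\delta'y^d$. Let $\Sigma$ be the set of critical values of $-P_0(y,1)/g(y,1)$. By scaling $P_0$ we can make $\Sigma$ as small as we like. For any monic $f$ of degree $a$, the curve $fg+P_0=0$ has an ordinary $b$-fold point at $o$. It has another singular point exactly when a critical value of $f(x,1)$ lies in $\Sigma$. In any compact family of such curves, the point $o$ is smoothed by adding $\delta x^d$ with $\delta$ sufficiently small. We do this from now on without mention.

If $a\ge4$, the proof of Lemma \ref{two} applies, after a small general perturbation of $P_0$.

Let $a=3$. Take $f=x^3+x^2z-tz^3$ and replace $P_0$ by $tP_0$. This gives the forms
\[
F_t=x^2R_0+tP,\qquad R_0=(x+z)g,\quad P=P_0-z^3g.
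\]
The loop $|t|=1/100$ is the product of $\sigma_3$ with an element of $\Z^3$, so $\tau$ has the value $\tau(\sigma_3)$ on it. The critical values of $f$ are $-t$ and $4/27-t$. They do not lie in $t\Sigma$ for $0<|t|\le1/100$. So we may shrink the loop to $|t|=r$, with $r$ arbitrarily small. For the same reason the pair $(R_0,P)$ is admissible.

Besides $o$, the curve $R_0=0$ has the $b$ nodes $(-1:y_j:1)$, where $y_j$ are the roots of $g$. Consider
\[
F_t+rx^2zE(y,z),\qquad t=re^{i\theta},
\]
where $E$ is a form of degree $b$ with $\deg_yE<b$. For small $r$, these curves are smooth near $x=0$ and keep their ordinary point at $o$. Near the $j$-th node the critical value is $rv_j+O(r^2)$, where
\[
v_j=e^{i\theta}P(y_j,1)+E(y_j,1).
\]
So we have a family in $U_{1,d}$ with par\-am\-eter space $S^1\times(\C^\times)^b$ and coordinates $(\theta,v_1,\dots,v_b)$. The loops in the $v_j$ are meridians. Hence $\tau$ has the same value on the loop $E=0$ as on a loop on which $E$ is constant, with large values at all $y_j$.

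For such an $E$, the form $R=R_0+rzE+\delta x^{d-2}$ is non-singular, and $|t|$ can be decreased from $r$ towards zero while $R$ stays fixed. Thus $\tau(\sigma_3)=\mu$, and this vanishes by Lemma \ref{double}.
\end{proof}

By \eqref{twist} and Lemma \ref{sigma}, the commuting images of $B_a$ and $B_b$ are both large. This contradicts $\rk\D=1$, and completes the proof of Theorem \ref{main}.

\section{Curves of genus $g$}\label{curves}

We prove Theorem \ref{mg}. Let $g\ge3$, and let $(\rho,p)$ be a period map on $\M_g$ with $\rk\D\le g-2$. Here $\rho$ is defined on the mapping class group $\Mod_g$.

A closed surface of genus $g$ is a cyclic chain of $g-1$ two-holed tori. It is also a cyclic chain of $g-1$ four-holed spheres, each glued to the next along two circles. All these pieces have connected complement. Any two-holed torus, resp.\ four-holed sphere, with connected complement is equivalent under $\Mod_g$ to each of the corresponding pieces. By Lemma \ref{large}(ii), the subgroup supported on such a subsurface is not large.

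Pull back the central extension $\widehat G$ to $\Mod_g$. Every Dehn twist about a non-separating curve has a unique lift with $\rot=0$, and these lifts are compatible with conjugation.

Let $\Mod_g^1$ be the mapping class group of the surface with one boundary component. By Wajnryb's theorem \cite[Thm.~5.3]{FM}, it has a presentation whose generators are twists about non-separating curves, and whose relations are the following:
\begin{itemize}
\item commutation relations and braid relations;
\item one chain relation, supported on a two-holed torus;
\item one lantern relation, supported on a four-holed sphere.
\end{itemize}
Both subsurfaces have connected complement, and the twists in the last two relations are written as conjugates of the generators.

Our lifts satisfy the relations of the first kind, since these only express that certain twists are conjugate. For each of the other two relations, the lifted sides differ by a central element. By Lemma \ref{large}(i), $\rot$ vanishes on both sides, so they are equal. Hence the extension splits over $\Mod_g^1$.

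The kernel of $\Mod_g^1\to\Mod_g$ is the fundamental group of the unit tangent bundle of the surface. It has no non-zero invariant homomorphism to $\R$. Therefore $H^2(\Mod_g,\R)\to H^2(\Mod_g^1,\R)$ is injective, and $\rho$ lifts to a homomorphism $\gamma\mapsto(\rho(\gamma),\psi_\gamma)$ from $\Mod_g$ to $\widehat G$.

Let $M$ be the moduli variety of curves with level $3$ structure. Using a partition of unity, we find a smooth function $\Phi$ on its universal cover with $\Phi\circ\gamma-\Phi=\psi_\gamma\circ p$ for $\gamma\in\pi_1(M)$. The form $d^c(k\circ p)-d\Im\Phi$ descends to $M$. So $p^*\omega$ is exact on $M$. Being semi-positive, it vanishes on every complete curve.

Now the Satake compactification of $M$ is projective, and its boundary has codimension at least two. So there is a complete curve through a general point of $M$ in a general direction. Hence $p$ is constant.\qed

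\begin{rem}
Theorem \ref{mg} also holds for an open substack of $\M_g$ whose complement has codimension at least two. Indeed, the fundamental group is the same, and $p$ extends by Riemann's theorem and the maximum principle.

This applies to the stack of non-hyperelliptic curves of genus $4$, which therefore has no non-constant morphism to a ball quotient stack. The assertion about stacks in \cite[Thm.~8.1(i)]{KR} should thus be read on the open substack of curves whose canonical model lies on a \emph{smooth} quadric. Kondo's statement about coarse moduli spaces is not affected.
\end{rem}

\section{Concluding remarks}

\begin{rem}
For quartic surfaces and cubic fourfolds, Proposition \ref{ts} gives $\rk\D\ge2$. For plane sextics the same bound follows from Theorem \ref{main}. It is attained by the classical period maps with values in domains of type IV. We do not know the smallest possible rank in general. In particular, we have not excluded families of abelian varieties over $U_{n,d}$ whose period domain has large rank.
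\end{rem}

\begin{rem}
In four of the five cases of Theorem \ref{main}, the period map of section \ref{hyp} is a known map to an arithmetic quotient. For plane quintics it has values in the ball of dimension $12$. Its monodromy is defined over $\Z[\mu_5]$, and the conjugate hermitian form has signature $(10,3)$, so discreteness does not follow from integrality. Our method does not decide whether some non-constant period map from $U_{1,5}$ to a ball has discrete monodromy.
\end{rem}

\begin{rem}
The proofs use that all meridians are conjugate, and so they do not apply to finite covers of the moduli stacks. Nor do they apply to maps of coarse moduli spaces with additional branch divisors. For complete intersections other than hypersurfaces and curves on a quadric, the question of \cite{KR} is not settled here.
\end{rem}

\end{document}
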